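\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\drm}{\,\mathrm{d}}
\newcommand{\Tmin}{T_{\min}}
\newcommand{\Cobs}{C_{\mathrm{obs}}}
\newcommand{\Cspec}{C_{\mathrm{spec}}}
\DeclareMathOperator{\ran}{Ran}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title[Landau levels and the heat equation on the Heisenberg group]{Landau levels, holomorphic functions and null-controllability of the heat equation on the Heisenberg group}
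\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the sets from which the heat equation on the Heisenberg group is null-controllable, together with the minimal control time.
This equation is the magnetic heat equation of the Landau operator at all field strengths at once, and its space-time is a complex domain.
Up to an arbitrarily small enlargement of $S$ and $T$, a set $S$ controls in time $T$ if and only if every bounded holomorphic function is dominated, at time $T$, by its values on $(0,T)\times S$.
No symmetry, connectedness or regularity of $S$ is required.
The proof separates the Landau levels by differential operators.

The method also gives the minimal control time of the Grushin equation on a cylinder from general open sets.
For the Landau operator in the plane and every thick set, we find the exact exponential rate, in the field strength, of the spectral inequality and of the control cost.
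\end{abstract}

\maketitle

\section{Introduction}

The \emph{sub-Laplacian}
\[
 L=-\sum_{j=1}^d\big(X_j^2+Y_j^2\big),\qquad
 X_j=\partial_{x_j}+\frac{y_j}{2}\partial_z,\qquad
 Y_j=\partial_{y_j}-\frac{x_j}{2}\partial_z,
\]
on the Heisenberg group $\HH=\CC^d\times\RR$, with coordinates $\zeta_j=x_j+iy_j$ and $z$, is the basic example of a subelliptic operator.
It also describes a charged particle in a constant magnetic field, for all field strengths simultaneously.
Indeed, on functions $e^{iBz}\phi(\zeta)$ it acts as the \emph{Landau operator} $H_B$, whose spectrum for $B\ne0$ consists of the Landau levels $(2n+d)|B|$, $n\in\NN_0$.

For a fixed field, the control theory of the heat equation is settled.
Pfeiffer and T\"aufer~\cite{PT} proved for $d=1$ and every \emph{thick} set $\Sigma\subset\RR^2$ the spectral inequality
\begin{equation}\label{eq:PT}
 \|\phi\|_{L^2(\RR^2)}\le Ce^{C(\sqrt E+|B|)}\|\phi\|_{L^2(\Sigma)}
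 \quad\text{for all }\phi\in\ran\one_{(-\infty,E]}(H_B).
\end{equation}
They deduced that the magnetic heat equation is null-controllable exactly from thick sets, as is the case for $B=0$~\cite{EV,WWZZ}.
Higher dimensions are treated in~\cite{OzT}.
The factor $e^{C|B|}$ cannot be avoided, and it is of the same order as the damping $e^{-|B|T}$ of the lowest Landau level.
This competition creates a positive minimal control time for $L$.
If, moreover, the control set depends on $z$, then it couples all field strengths, and estimates for a fixed $B$ no longer decide anything.

In this article, we determine when the equation
\begin{equation}\label{eq:heat}
 \partial_t\mathsf y+L\mathsf y=\one_S f\quad\text{in }(0,T)\times\HH,\qquad \mathsf y(0)=\mathsf y_0\in L^2(\HH),
\end{equation}
can be steered to zero, for an \emph{arbitrary} set $S\subset\HH$, up to an arbitrarily small enlargement of $S$ and $T$.
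The criterion is a maximum principle for holomorphic functions of $d+1$ variables (Theorem~\ref{thm:main}).
It takes the place that thickness has for the usual heat equation and that the geometric control condition~\cite{BLR} has for waves.

Previous results on null-controllability for $L$ concern sets which are invariant in the $z$ direction.
Beauchard and Cannarsa~\cite{BC} proved, on a bounded domain, that such tubes control in large but not in small time.
Beauchard, Dard\'e and Ervedoza~\cite{BDE} computed the minimal time for a slab observed from the boundary.
For general open sets, one has approximate controllability with bounds on its cost~\cite{LL}.
More is known for the Grushin operator $-\partial_x^2-x^2\partial_\varphi^2$, which is a quotient of $L$.
The minimal time phenomenon was discovered there in~\cite{BCG}; see~\cite{HWY} for recent results with thick sets.
Koenig~\cite{Koenig} had the idea of disproving controllability by means of holomorphic solutions and Runge's theorem.
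Duprez and Koenig~\cite{DK} and Dard\'e, Koenig and Royer~\cite{DKR} complemented this lower bound on the time by an upper bound for control sets containing a path across all values of $\varphi$.
The two bounds agree in many geometries, but not in general.
To our knowledge, no necessary and sufficient condition for general sets was available for either operator.

The main point of this article is that the holomorphic obstruction is the \emph{only} one.
Holomorphic solutions form just one of infinitely many Landau levels, and different levels might cancel each other on $S$.
We rule this out by three observations.
First, the level on which $L=-im\partial_z$ is annihilated by a \emph{differential} operator, so finitely many levels can be separated locally.
Second, each level is a holomorphic solution in disguise, running at a speed proportional to $|m|$.
Hence high levels are controlled in a short time.
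Third, this permits an iteration in the manner of Lebeau and Robbiano~\cite{LR} in which the cutoff is placed on the level as well as on the energy.

Section~\ref{sec:results} states the results.
Section~\ref{sec:tools} collects facts on Landau levels and holomorphic functions, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.
Section~\ref{sec:quotients} treats compact nilmanifolds and the Grushin cylinder.
Section~\ref{sec:applications} contains the strong field asymptotics of~\eqref{eq:PT} and examples.

\section{Definitions and main results}\label{sec:results}

The group law on $\HH$ is $(\zeta,z)(\zeta',z')=(\zeta+\zeta',z+z'+\frac12\im(\zeta\cdot\overline{\zeta'}))$, with neutral element $e$.
Lebesgue measure, denoted by $|\cdot|$, is invariant under left and right translations and under inversion.
The fields $X_j,Y_j,\partial_z$ are left-invariant.
Let $U_\epsilon$ be the open ball of radius $\epsilon$ around $e$ in the Riemannian metric for which they are orthonormal.
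Then $S^\epsilon:=S\,U_\epsilon$ is the $\epsilon$-neighbourhood of $S$.
Unlabelled norms are $L^2$-norms over the whole space, and $C$ may change from line to line.

Equation~\eqref{eq:heat} is \emph{null-controllable from $S$ in time $T$} if for each $\mathsf y_0$ some $f\in L^2((0,T)\times S)$ leads to $\mathsf y(T)=0$.
By duality, this is equivalent to
\begin{equation}\label{eq:obs}
 \|e^{-TL}u_0\|\le C\|e^{-tL}u_0\|_{L^2((0,T)\times S)}\quad\text{for all }u_0\in L^2(\HH).
\end{equation}
The infimum of these times is $\Tmin(S)\in[0,\infty]$.

On space-time we use the complex coordinates $\zeta$ and
\[
 w:=z+i\Big(d\cdot t+\frac{|\zeta|^2}{4}\Big).
\]
They identify $(0,\infty)\times\HH$ with the Siegel domain $\{\im w>|\zeta|^2/4\}\subset\CC^{d+1}$, cf.~\cite[Chapter~XII]{Stein}.
A function of $(t,\zeta,z)$ is called \emph{holomorphic} if it is holomorphic in $(\zeta,w)$.

\begin{definition}
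A set $S\subset\HH$ satisfies the \emph{holomorphic control condition} $(\mathrm H_T)$ if
\[
 \sup_{\{T\}\times\HH}|F|\le\sup_{(0,T)\times S}|F|
 \quad\text{for all bounded holomorphic $F$ on $(0,\infty)\times\HH$}.
\]
We write $\tau(S)\in[0,\infty]$ for the infimum of such $T>0$.
\end{definition}

By translation in time, $(\mathrm H_T)$ implies $(\mathrm H_{T'})$ for $T'>T$.

\begin{theorem}\label{thm:main}
Let $S\subset\HH$ be measurable and $T>0$.
\begin{enumerate}[(i)]
\item If~\eqref{eq:heat} is null-controllable from $S$ in time $T$, then $S$ satisfies $(\mathrm H_T)$.
\item If $S$ satisfies $(\mathrm H_T)$, then~\eqref{eq:heat} is null-controllable from $S^\epsilon$ in time $T+\epsilon$ for every $\epsilon>0$.
\end{enumerate}
In particular, $\Tmin(S^\epsilon)\le\tau(S)\le\Tmin(S)$ for every $\epsilon>0$.
\end{theorem}

We add a few comments.
\begin{enumerate}
\item \textbf{The minimal time is determined.}
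For $r'<r$ we have $\tau(S^r)\le\Tmin(S^r)\le\tau(S^{r'})$.
By monotonicity, $\Tmin(S^r)=\tau(S^r)$ for all but countably many $r>0$.
Some enlargement is unavoidable, since a dense null set has $\tau=0$ and $\Tmin=\infty$.
We do not decide what happens at the critical time itself.
\item \textbf{Holomorphic curves replace rays.}
Condition $(\mathrm H_T)$ says that the slice $\{T\}\times\HH$ lies in the holomorphic hull of $(0,T)\times S$.
It holds if each point of the slice lies on a compact holomorphic curve with boundary in $(0,T)\times S$.
\item \textbf{Thickness is not the right notion here.}
An arbitrarily thin horizontal hole of radius $r$ costs the time $r^2/(4d)$ (Corollary~\ref{cor:plate}).
An array of right-handed helical tubes controls in finite time, whereas a sparse array of left-handed ones never does (Corollary~\ref{cor:helix}).
\end{enumerate}

The same method applies to quotients of $\HH$.

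\begin{theorem}\label{thm:nil}
Let $\Gamma\subset\HH$ be a discrete cocompact subgroup.
Then Theorem~\ref{thm:main} holds on $\Gamma\backslash\HH$, with $(\mathrm H_T)$ required for $\Gamma$-invariant functions $F$ only.
\end{theorem}

For the Grushin operator the condition can be evaluated completely.
Let $\TT=\RR/2\pi\ZZ$, and put
\[
 a(\omega):=\sup_{\varphi\in\TT}\ \inf\{|x|:(x,\varphi)\in\omega\}\in[0,\infty]
 \quad\text{for }\omega\subset\RR\times\TT .
\]

\begin{theorem}\label{thm:Grushin}
Let $\omega\subset\RR\times\TT$ be open.
Assume that, for some $\ell>0$, it contains a disc of fixed radius in every strip $[x,x+\ell]\times\TT$.
Then the minimal null-control time of $\partial_t-\partial_x^2-x^2\partial_\varphi^2$ from $\omega$ satisfies
\[
 \tfrac12a(\overline\omega)^2\le\Tmin(\omega)\le\tfrac12a(\omega)^2 .
\]
\end{theorem}

The assumption on strips serves the functions independent of $\varphi$, which solve the heat equation on $\RR$.
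The lower bound is the one of~\cite{Koenig,DK,DKR}.
The upper bound is new: $\omega$ need not contain any path around the cylinder.
We do not treat boundary conditions in $x$.

Finally, let $d=1$ and let $\Sigma\subset\RR^2$ be \emph{thick}, that is, its intersections with all squares of some fixed size have measure bounded from below.
For $V>0$, let $v_V^\Sigma$ be the bounded solution of $(-\Delta+V\one_\Sigma)v=1$.
This is the mean lifetime of a Brownian motion with generator $\Delta$ which is killed at rate $V$ in $\Sigma$.
Define
\[
 \cT(\Sigma):=\inf_{V>0}\|v_V^\Sigma\|_\infty=\lim_{V\to\infty}\|v_V^\Sigma\|_\infty .
\]
Let $\Cspec(B,E)$ be the best constant in $\|\phi\|\le\Cspec\|\phi\|_{L^2(\Sigma)}$ on $\ran\one_{(-\infty,E]}(H_B)$.
Let $\Cobs(B,T)$ be the best constant in the analogue of~\eqref{eq:obs} for $H_B$ and $\Sigma$.

\begin{theorem}\label{thm:Landau}
For every measurable thick set $\Sigma\subset\RR^2$, all $N\ge1$ and all $T>0$,
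\[
 \lim_{B\to\infty}\frac{\log\Cspec(B,NB)}{B}=\cT(\Sigma),\qquad
 \lim_{B\to\infty}\frac{\log\Cobs(B,T)}{B}=\cT(\Sigma)-T .
\]
Moreover, $\Tmin(\Sigma\times\RR)=\cT(\Sigma)$.
\end{theorem}

No enlargement of $\Sigma$ is needed here.
For the complement of a strip of width $2a$ one finds $\cT=a^2/2$, the value familiar from~\cite{BC,BDE}.
The torsion function, of which $v_V^\Sigma$ is a penalized version, also governs the Dirichlet--Pauli operator in strong fields~\cite{HS}.

\section{Landau levels and holomorphic solutions}\label{sec:tools}

\subsection{Landau levels and analyticity}

Put $D:=-i\partial_z$ and
\[
 A_j:=X_j+iY_j=2\partial_{\bar\zeta_j}+\tfrac12\zeta_jD .
\]
The operators $L\ge0$ and $D$ are self-adjoint and commute.
From $[X_j,Y_j]=-\partial_z$ we get
\begin{equation}\label{eq:ladder}
 L=\sum_jA_j^*A_j+dD,\qquad LA_j=A_j(L-2D),\qquad LA_j^*=A_j^*(L+2D).
\end{equation}
We call the integers $m=\pm(2n+d)$, $n\in\NN_0$, \emph{levels}, and set $\cH_m:=\ker(L-mD)$.
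By Fourier transform in $z$ and the spectrum of $H_B$,
\[
 L^2(\HH)=\bigoplus_m\cH_m .
\]
Complex conjugation maps $\cH_m$ onto $\cH_{-m}$.
For a word $\alpha\in\{1,\dots,d\}^n$, let $A^\alpha:=A_{\alpha_1}\cdots A_{\alpha_n}$.
Let $f\in\cH_{2n+d}$ have bounded energy, that is, bounded spectral support with respect to $L$.
By~\eqref{eq:ladder}, $\sum_j\|A_jf\|^2=2n\|D^{1/2}f\|^2$, and $A_jf\in\cH_{2n-2+d}$ if $n\ge1$.
By induction,
\begin{equation}\label{eq:lower}
 A^\alpha f\in\cH_d,\qquad \sum_{\alpha\in\{1,\dots,d\}^n}\|A^\alpha f\|^2=2^nn!\,\|D^{n/2}f\|^2 .
\end{equation}

Let $\cE(\Lambda,\kappa)$ be the joint spectral subspace on which $L\le\Lambda$ and $|D|\le\kappa$.
On it, $X_j$ and $Y_j$ have norm at most $\sqrt\Lambda$, and by~\eqref{eq:ladder} they map it into $\cE(\Lambda+2\kappa,\kappa)$.
Thus every product $W$ of $r$ of these fields satisfies
\begin{equation}\label{eq:Bernstein}
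 \|Wf\|\le(\Lambda+2r\kappa)^{r/2}\|f\|,\qquad f\in\cE(\Lambda,\kappa).
\end{equation}
This is a form of the magnetic Bernstein inequalities of~\cite{PT,OzT}.
Let $\mathbb D_R$ denote the closed complex polydisc with all radii equal to $R$.

\begin{lemma}\label{lem:analytic}
Let $f\in\cE(\Lambda,\kappa)$ and $R>0$.
For almost every $g$, the function $h\mapsto f(gh)$ on $\HH=\RR^{2d+1}$ has an entire extension $\Phi_g$, and $M_R(g):=\sup_{\mathbb D_R}|\Phi_g|$ satisfies
\[
 \|M_R\|\le e^{C_R(1+\sqrt\Lambda+\kappa)}\|f\|.
\]
\end{lemma}

\begin{proof}
For $h=(\xi,s)\in\RR^{2d}\times\RR$ and $Z_\xi:=\sum_j(\xi_jX_j+\xi_{j+d}Y_j)$, right translation by $h$ is $e^{Z_\xi}e^{isD}$.
For complex $h\in\mathbb D_{2R}$, \eqref{eq:Bernstein} bounds the series $\sum_rZ_\xi^re^{isD}f/r!$ in norm by
\[
 e^{2R\kappa}\sum_r\frac{(8dR)^r}{r!}\big(\Lambda^{r/2}+(2r\kappa)^{r/2}\big)\|f\|\le e^{C_R(1+\sqrt\Lambda+\kappa)}\|f\| .
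\]
Here we used $r^r\le e^rr!$ and $\sum_rb^r/\sqrt{r!}\le\sqrt2e^{b^2}$.
Hence $h\mapsto f(\cdot\,h)$ is an entire $L^2$-valued function $\sum_\beta c_\beta h^\beta$.
We have $M_R\le\sum_\beta|c_\beta|R^{|\beta|}$ almost everywhere, and Cauchy's estimates on $\mathbb D_{2R}$ finish the proof.
\end{proof}

The next lemma is a consequence of the Remez inequality; see Appendix~\ref{app}.

\begin{lemma}\label{lem:Remez}
Let $n\in\NN$, $\eta>0$ and $\theta\in(0,1)$.
There are $R\ge4$ and $C$ such that all entire $\Phi$ on $\CC^n$ and all measurable $E\subset[-1,1]^n$ with $|E|\ge\eta$ satisfy
\[
 \sup_{\mathbb D_2}|\Phi|\le C\|\Phi\|_{L^2(E)}^{1-\theta}\Big(\sup_{\mathbb D_R}|\Phi|\Big)^\theta .
\]
\end{lemma}

We call $\omega'\subset\HH$ \emph{thick} if there are $\ell,\eta>0$ with $|\{h\in[-\ell,\ell]^{2d+1}:gh\in\omega'\}|\ge\eta$ for all $g$.
The following spectral inequality is obtained by Kovrijkine's method~\cite{Kov}, as in~\cite{PT}.
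For a general Riemannian result of this kind, see~\cite{DLR}.

\begin{lemma}\label{lem:spectral}
If $\omega'$ is thick, then $\|f\|\le e^{C(1+\sqrt\Lambda+\kappa)}\|f\|_{L^2(\omega')}$ for all $\Lambda,\kappa\ge0$ and $f\in\cE(\Lambda,\kappa)$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:Remez}, rescaled by $\ell$ and with $\theta=1/2$, gives for a fixed $R$
\[
 |f(g)|^2\le C\Big(\int_{[-\ell,\ell]^{2d+1}}(\one_{\omega'}|f|^2)(gh)\drm h\Big)^{1/2}M_R(g).
\]
Integration in $g$ yields $\|f\|^2\le C\|f\|_{L^2(\omega')}\|M_R\|$.
Now apply Lemma~\ref{lem:analytic}.
\end{proof}

\subsection{Holomorphic solutions}

The $d+1$ fields $A_j$ and $\partial_t+dD$ are independent and annihilate $\zeta$ and $w$.
Therefore a smooth function $F$ is holomorphic if and only if
\[
 A_jF=0\quad(j=1,\dots,d)\qquad\text{and}\qquad\partial_tF+dDF=0 .
\]
By~\eqref{eq:ladder}, holomorphic functions solve the heat equation, and $e^{-tL}F_0$ is holomorphic for $F_0\in\cH_d$.
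Left translations preserve holomorphy, since
\begin{equation}\label{eq:w}
 w(t,gh)=w(0,g)+w(t,h)+\tfrac i2\,\bar\zeta\cdot\zeta'\qquad\text{for }g=(\zeta,z),\ h=(\zeta',z').
\end{equation}

Fix $\epsilon>0$ and put $\delta:=\epsilon/4$.
Choose $\chi\in C_0^\infty((-\delta,\delta)\times U_\epsilon)$ which depends only on $|\zeta|^2+|w|^2$, is supported in a small ball of $\CC^{d+1}$, has integral one, and obeys the Gevrey bounds
\begin{equation}\label{eq:Gevrey}
 \|\partial^\beta\chi\|_\infty\le C^{|\beta|+1}(|\beta|!)^2 .
\end{equation}
The change of variables $(t,\zeta,z)\mapsto(\zeta,w)$ has constant Jacobian.
So the mean value property gives, for holomorphic $F$,
\begin{equation}\label{eq:mean}
 F(s,g)=\iint\chi(\sigma,h)F(s+\sigma,gh)\drm\sigma\drm h,\qquad s\ge\delta .
\end{equation}

We use the bounded holomorphic weight $k:=(w+i)^{-d-1}$.
It has no zeros, and $k(0,\cdot)$ is square integrable and tends to zero at infinity.
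By~\eqref{eq:w} and $|\zeta|^2\le4|w+i|$,
\begin{equation}\label{eq:k}
 |k(t,g)|\le|k(0,g)|\le C|k(0,gh)|\qquad\text{for }t\ge0,\ h\in U_\epsilon .
\end{equation}

\begin{lemma}\label{lem:hull}
Let $S$ satisfy $(\mathrm H_T)$.
\begin{enumerate}[(i)]
\item The set $S^{\epsilon/2}$ is thick.
\item Let $F(s)=e^{-sL}F_0$ with $F_0\in\cH_d$, and let $\Psi\ge0$ be such that
\[
 |F(s,g)|^2\le\int_{-\delta}^\delta\int_{U_\epsilon}\Psi(s+\sigma,gh)\drm h\drm\sigma\qquad\text{for all }(s,g)\in(\delta,T+\delta)\times S .
\]
Then $\|F(T+\delta)\|^2\le C\int_0^{T+2\delta}\int_{S^\epsilon}\Psi$, with $C$ independent of $F$ and $\Psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Applying $(\mathrm H_T)$ to $k(t,g_0^{-1}g)$ gives $|k(T,e)|\le\sup_{g\in S}|k(0,g_0^{-1}g)|$.
Hence $g_0^{-1}S$ meets a compact set that does not depend on $g_0$.
Consequently, $g_0^{-1}S^{\epsilon/2}$ contains a left translate of $U_{\epsilon/2}$ inside a fixed cube.

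(ii) By~\eqref{eq:mean}, $F$ is bounded on $\{s\ge\delta\}$.
Apply $(\mathrm H_T)$ to $F(s+\delta,g)k(s,g_0^{-1}g)$.
With~\eqref{eq:k} and the hypothesis, we obtain
\[
 |F(T+\delta,g_0)|^2|k(T,e)|^2\le C\int_0^{T+2\delta}\int_{S^\epsilon}\Psi(s,g)\,|k(0,g_0^{-1}g)|^2\drm g\drm s .
\]
It remains to integrate in $g_0$.
\end{proof}

\section{Null-controllability from arbitrary sets}\label{sec:proof}

\subsection{Necessity of the holomorphic control condition}

\begin{proof}[Proof of Theorem~\ref{thm:main} (i)]
Let $F$ be bounded and holomorphic, and let $u:=F^jk$ with $j\in\NN$.
This is a holomorphic function, dominated by a multiple of $|k(0,\cdot)|$.
Differentiating~\eqref{eq:mean}, with $\delta$ arbitrarily small, shows that $u\in C^1((0,\infty);L^2)$ and $Lu(t)\in L^2$.
Since $L$ is essentially self-adjoint on $C_0^\infty(\HH)$, it follows that $u(t+s)=e^{-tL}u(s)$ for $s>0$.
Apply~\eqref{eq:obs} to $u(s)$ and let $s\to0$.
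By dominated convergence,
\[
 \|F(T)^jk(T)\|\le C\sqrt T\,\|k(0)\|\Big(\sup_{(0,T)\times S}|F|\Big)^j .
\]
Taking $j$-th roots and letting $j\to\infty$ gives $(\mathrm H_T)$.
\end{proof}

\subsection{Separation of Landau levels}

From now on, $S$ satisfies $(\mathrm H_T)$, and we put $\omega:=S^\epsilon$ and $\omega':=S^{\epsilon/2}$.
For $N\in\NN$, let $P_N$ be the orthogonal projector onto
\[
 \bigoplus_{|m|\le N}\cH_m+\ran\one_{[0,N^3]}(L).
\]
The $P_N$ increase and commute with $L$ and $D$.
The range of $1-P_N$ consists of the functions with levels $|m|>N$ \emph{and} energies above $N^3$.

\begin{proposition}\label{prop:key}
There are $C_*,N_*\ge1$ with the following property.
Let $N\ge N_*$ be even, $u_0\in\ran P_N$ and $u(t)=e^{-tL}u_0$.
Put $\cO(t):=\|u\|_{L^2((0,t)\times\omega)}$ and $T_N:=2d(T+2\delta)/N$.
Then
\begin{align}
 \|u(T+3\delta)\|&\le e^{C_*N^2}\cO(T+3\delta),\label{eq:first}\\
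 \|(1-P_{N/2})u(T_N)\|&\le e^{C_*N^2}\cO(T_N).\label{eq:next}
\end{align}
\end{proposition}

\begin{proof}
Constants in this proof do not depend on $N$ or $u_0$, and $N$ is assumed to be large.
By density, we may assume that $u_0$ has bounded energy, so that $u$ is smooth.
Decompose
\[
 u=\sum_{|m|\le N}u_m+u_\infty,\qquad u_m(t)\in\cH_m .
\]
The remainder $u_\infty$ has levels $|m'|>N$ and energy at most $N^3$.
Since $L=m'D$ on $\cH_{m'}$, we have $u_\infty(t)\in\cE(N^3,N^2)$.
Let $\nu\le N+1$ be the number of levels with $|m|\le N$, and put
\[
 Q:=\prod_{|m|\le N}(L-mD).
\]
Then $Qu=Qu_\infty$.
On $\cH_{m'}$ with $|m'|\ge N+1$, each factor equals $(m'-m)D=(1-m/m')L$.
Hence
\begin{equation}\label{eq:factors}
 |L-mD|\ge|D|\quad\text{and}\quad|L-mD|\ge\frac{L}{N+1}\qquad\text{on these levels.}
\end{equation}

\emph{Step 1: The high levels.}
We claim that
\begin{equation}\label{eq:step1}
 \|Qu_0\|\le e^{CN^2}\cO(1/\lambda),\qquad\lambda:=4N^3 .
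\end{equation}
Fix $0\le\psi\in C_0^\infty((0,1)\times(-1,1))$ with integral one, obeying bounds as in~\eqref{eq:Gevrey}.
Set $\psi_\lambda(t,s):=\lambda^2\psi(\lambda t,\lambda s)$ and
\[
 f:=\iint\psi_\lambda(t,s)\,e^{-tL+isD}Qu_0\drm t\drm s\ \in\cE(N^3,N^2).
\]
On $\cE(N^3,N^2)$ and for $(t,s)$ in the support of $\psi_\lambda$, we have $\|e^{-tL+isD}-1\|\le1/2$.
Therefore $\|Qu_0\|\le2\|f\|$.
On solutions, $L-mD$ acts as $-\partial_t+im\partial_z$.
Integration by parts thus gives
\[
 f(\zeta,z)=\iint\Big(\prod_{|m|\le N}(\partial_t-im\partial_s)\psi_\lambda\Big)(t,s)\,u(t,\zeta,z+s)\drm t\drm s .
\]
The bracket is bounded by $\lambda^2(\lambda(N+1))^\nu C^{\nu+1}(\nu!)^2\le e^{CN^2}$.
Translates of $\omega'$ by $|s|<1/\lambda$ in the $z$ direction lie in $\omega$.
So Minkowski's inequality gives $\|f\|_{L^2(\omega')}\le e^{CN^2}\cO(1/\lambda)$.
The set $\omega'$ is thick by Lemma~\ref{lem:hull}~(i), and Lemma~\ref{lem:spectral} yields~\eqref{eq:step1}.
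By~\eqref{eq:factors}, we conclude
\begin{equation}\label{eq:high}
 \|\one_{[1,\infty)}(L)u_\infty(0)\|\le(N+1)^\nu\|Qu_0\|\le e^{CN^2}\cO(1/\lambda).
\end{equation}

\emph{Step 2: A single level.}
We claim that for each level with $|m|\le N$,
\begin{equation}\label{eq:step2}
 \Big\|\one_{[1,\infty)}(L)\,u_m\Big(\frac{d(T+\delta)}{|m|}\Big)\Big\|\le e^{CN^2}\cO\Big(\frac{d(T+2\delta)}{|m|}\Big).
\end{equation}
The equation is invariant under complex conjugation, so we may assume $m=2n+d>0$.
A tilde will denote the change of time $\tilde u(s):=u(sd/m)$.
For $\alpha\in\{1,\dots,d\}^n$ put
\[
 W_\alpha:=A^\alpha D\prod_{|m'|\le N,\ m'\ne m}(L-m'D),\qquad F_\alpha:=W_\alpha\tilde u_m,\qquad G_\alpha:=W_\alpha\tilde u_\infty .
\]
Then $W_\alpha\tilde u=F_\alpha+G_\alpha$.

We have $F_\alpha=c\,A^\alpha D^\nu\tilde u_m$ with the non-zero integer $c=\prod_{m'\ne m}(m-m')$.
By~\eqref{eq:lower}, $F_\alpha(s)\in\cH_d$.
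Moreover, $\partial_s\tilde u_m=-dD\tilde u_m$, so that $F_\alpha(s)=e^{-sL}F_\alpha(0)$ is holomorphic.
On the part of $\cH_m$ with energy at least one we have $D\ge1/N$.
So~\eqref{eq:lower} also gives
\begin{equation}\label{eq:Flarge}
 \|\one_{[1,\infty)}(L)\tilde u_m(s)\|^2\le N^{2\nu+n}\sum_\alpha\|F_\alpha(s)\|^2 .
\end{equation}

The function $G_\alpha$ is controlled by Step~1.
Indeed, by~\eqref{eq:Bernstein} and $2n\le N$, the norm of $A^\alpha$ on $\cE(N^3,N^2)$ is at most $(8N^3)^{n/2}$.
With the first inequality in~\eqref{eq:factors}, we get for all $s\ge0$
\begin{equation}\label{eq:Gsmall}
 \|G_\alpha(s)\|\le(8N^3)^{n/2}\|Qu_0\|\le e^{CN^2}\cO(1/\lambda).
\end{equation}

Now insert $F_\alpha=W_\alpha\tilde u-G_\alpha$ into the right-hand side of~\eqref{eq:mean}.
In $W_\alpha\tilde u$, replace each $L$ by $-(m/d)\partial_s$.
The resulting operator is invariant under left translations and translations in time.
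It therefore acts in the same way in the variables $(\sigma,h)$, and we move it onto $\chi$.
Its order is $n+\nu\le2N$.
The operators $\partial_\sigma$, $D$, $\partial_{\bar\zeta_j}$ and multiplication by $\zeta_j$ all commute.
Hence the transposed operator is a sum of at most $2^{2N}$ derivatives of order at most $2N$, with coefficients bounded by $(CN)^{2N}$ on the support of $\chi$.
By~\eqref{eq:Gevrey} and the Cauchy--Schwarz inequality, the hypothesis of Lemma~\ref{lem:hull}~(ii) holds for $F_\alpha$ with
\[
 \Psi=e^{CN^2}|\tilde u|^2+C|G_\alpha|^2 .
\]
That lemma and~\eqref{eq:Gsmall} give
\[
 \|F_\alpha(T+\delta)\|\le e^{CN^2}\cO\big(d(T+2\delta)/m\big),
\]
because $1/\lambda\le d(T+2\delta)/N$.
There are at most $d^N$ words $\alpha$, so~\eqref{eq:Flarge} proves~\eqref{eq:step2}.

\emph{Step 3: Conclusion.}
The norm of each spectral component of $u(t)$ decreases in $t$.
Summing~\eqref{eq:high} and~\eqref{eq:step2} over $N/2<|m|\le N$ therefore gives~\eqref{eq:next}.
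Summing over all $|m|\le N$ gives
\[
 \|\one_{[1,\infty)}(L)u(t)\|\le e^{CN^2}\cO(T+2\delta)\qquad\text{for }t\ge T+2\delta .
\]
Lemma~\ref{lem:spectral}, applied to $\one_{[0,1)}(L)u(t)\in\cE(1,1)$, shows that
\[
 \|u(t)\|\le C\|u(t)\|_{L^2(\omega)}+C\|\one_{[1,\infty)}(L)u(t)\| .
\]
Averaging over $t\in(T+2\delta,T+3\delta)$ yields~\eqref{eq:first}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} (ii)}

Let $N_0\ge N_*$ be large and even, and put $N_j:=2^jN_0$.
We build the control in stages $j=0,1,2,\dots$.
Stage $j$ has an active phase of length $t_j$, where $t_0:=T+3\delta$ and $t_j:=T_{N_j}$ for $j\ge1$.
It is followed by a phase without control of length $7C_*/N_j$.
The total length is $T+3\delta+O(1/N_0)$, which is less than $T+\epsilon$ if $N_0$ is large.

Let $\mathsf y_j$ be the state at the beginning of stage $j$.
For $j\ge1$, assume inductively that $P_{N_{j-1}}\mathsf y_j=0$.
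By~\eqref{eq:first} if $j=0$, and by~\eqref{eq:next} otherwise,
\[
 |\langle \mathsf y_j,e^{-t_jL}u_0\rangle|\le e^{C_*N_j^2}\|\mathsf y_j\|\,\|e^{-tL}u_0\|_{L^2((0,t_j)\times\omega)}\qquad\text{for all }u_0\in\ran P_{N_j}.
\]
The Riesz representation theorem provides a control $f_j\in L^2((0,t_j)\times\omega)$ with
\[
 \|f_j\|\le e^{C_*N_j^2}\|\mathsf y_j\|
\]
which steers $\mathsf y_j$ into $\ker P_{N_j}$.
If $N_0$ is large, the state at the end of the active phase has norm at most $e^{2C_*N_j^2}\|\mathsf y_j\|$.
Its energy exceeds $N_j^3$, so the phase without control multiplies the norm by at most $e^{-7C_*N_j^2}$.
Thus $P_{N_j}\mathsf y_{j+1}=0$, and
\[
 \|\mathsf y_{j+1}\|\le e^{-5C_*N_j^2}\|\mathsf y_j\|,\qquad
 \|f_{j+1}\|\le e^{4C_*N_j^2}\|\mathsf y_{j+1}\|\le e^{-C_*N_j^2}\|\mathsf y_0\| .
\]
The concatenation of the $f_j$ is therefore square integrable.
The corresponding solution is continuous in $L^2$ and $\mathsf y_j\to0$, so it vanishes at the end of all stages.
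\qed

\section{Nilmanifolds and the Grushin cylinder}\label{sec:quotients}

Functions on a left quotient $M$ of $\HH$ are invariant functions on $\HH$.
Left-invariant operators and right translations act on them, and in both cases below right translations preserve the measure of $M$.
So~\eqref{eq:ladder}--\eqref{eq:Bernstein}, \eqref{eq:mean} and Lemmas~\ref{lem:analytic} and~\ref{lem:spectral} remain valid with the same proofs.

The one new feature is that $L^2(M)=\ker D\oplus\bigoplus_m\cH_m$, where $\cH_m$ now denotes $\ker(L-mD)\ominus\ker D$.
We count the component in $\ker D$ as part of $u_\infty$.
It satisfies~\eqref{eq:factors}, because $L-mD=L$ there.
Hence Proposition~\ref{prop:key} and the construction of the control carry over to any $\omega\supset S^\epsilon$, once the following two facts are checked.
\begin{enumerate}[(A)]
\item There is a thick set $\omega'$ whose small translates in the $z$ direction lie in $\omega$.
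\item Lemma~\ref{lem:hull}~(ii) holds on $M$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:nil}]
Since $M$ is compact, we can replace $k$ by $1$ in the proofs of Theorem~\ref{thm:main}~(i) and Lemma~\ref{lem:hull}~(ii).
In the latter, note that $h\mapsto gh$ covers each point of $M$ a bounded number of times as $h$ runs through $U_\epsilon$.
This gives necessity and~(B).
Condition $(\mathrm H_T)$ forces $S\ne\emptyset$, so~(A) holds with $\omega'=S^{\epsilon/2}$ by compactness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Grushin}]
Let $d=1$ and map $\HH$ onto $M=\RR\times\TT$ by $(x+iy,z)\mapsto(x,\varphi)$ with $\varphi=z-xy/2$.
Then $X=\partial_x$, $Y=-x\partial_\varphi$ and $D=-i\partial_\varphi$, so $L$ is the Grushin operator.
Right translation by $h=(\xi_1,\xi_2,s)$ sends $(x,\varphi)$ to $(x+\xi_1,\varphi+s-x\xi_2-\xi_1\xi_2/2)$.
The function
\[
 q:=e^{i(w+i\zeta^2/4)}=e^{i\varphi-t-x^2/2}
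\]
is holomorphic, and solutions in $\cH_1$ are power series in $q$ without constant term.

For the upper bound, let $a>a(\omega)$ and $T>a^2/2$.
Since $\omega$ is open and $\TT$ is compact, there is a compact set $S\subset\omega\cap\{|x|<a\}$ which meets every line $\{\varphi=\mathrm{const}\}$.
For small $\epsilon$ we have $SU_\epsilon\subset\omega$.
The values of $q$ on $(\delta,T+\delta)\times S$ include the whole circle $|q|=e^{-\delta-a^2/2}$.
By the maximum principle and the Schwarz lemma, a solution $F$ in $\cH_1$ satisfies
\[
 |F(T+\delta,x,\varphi)|\le e^{-x^2/2}\sup_{(\delta,T+\delta)\times S}|F| .
\]
For $g\in S$, the image of Lebesgue measure on $U_\epsilon$ under $h\mapsto gh$ has uniformly bounded density.
This proves~(B).
For~(A), take the union of the discs in the hypothesis with their radii halved.
It is thick because $\xi_1$ moves $x$ and $s$ sweeps through $\TT$.
Hence $\Tmin(\omega)\le T+\epsilon$.

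For the lower bound we follow~\cite{Koenig,DK}.
Let $T<a^2/2$ with $a<a(\overline\omega)$.
Then $\omega$ misses a rectangle $\{|x|\le a,\ |\varphi-\varphi_0|<\gamma\}$.
On $(0,T)\times\omega$, the function $q$ takes its values in
\[
 K:=\{|q|\le1\}\setminus\{|q|>e^{-a^2/2},\ |\arg q-\varphi_0|<\gamma\}.
\]
This compact set has connected complement and does not contain $q_0:=e^{i\varphi_0-T}$.
By Runge's theorem, there is a polynomial $p$ with $\sup_K|p|<1<|p(q_0)|$.
The solutions $q\,p(q)^j$ violate~\eqref{eq:obs} as $j\to\infty$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{The Landau operator in strong fields}

We prove Theorem~\ref{thm:Landau}.
Let $d=1$ and $B>0$, and identify $\RR^2$ with $\CC$ and $\phi$ with $e^{iBz}\phi$.
The lowest Landau level consists of the square integrable functions $\phi=fe^{-B|\zeta|^2/4}$ with $f$ entire.
Lemma~\ref{lem:analytic} holds for fixed $B$, with $\kappa=B$ and the norm of $L^2(\RR^2)$, by the same proof.

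With a Brownian motion $(b_s)$ generated by $\Delta$, the Feynman--Kac formula reads
\begin{equation}\label{eq:FK}
 v_V^\Sigma(x)=\int_0^\infty\mathbb E_x\exp\Big(-V\int_0^t\one_\Sigma(b_s)\drm s\Big)\drm t .
\end{equation}
For thick $\Sigma$, the expected time spent in $\Sigma$ during $[0,1]$ is bounded from below uniformly in $x$.
By the Markov property, the integrand is at most $Ce^{-ct}$, where $C,c>0$ depend only on $V$ and the thickness parameters.
In particular, $v_V^\Sigma$ is bounded, and so are its Laplacian and its gradient.

\begin{lemma}\label{lem:LLL}
Let $\Sigma$ be thick, $v:=v_V^\Sigma$ and $\mu:=\|v\|_\infty$.
Every $\phi$ in the lowest Landau level satisfies
\[
 \|\phi\|^2\le V\mu(1+2B\mu)\,e^{2B\mu}\|\phi\|_{L^2(\Sigma)}^2 .
\]
\end{lemma}

\begin{proof}
Put $\psi:=B(v+|\zeta|^2/4)$ and $p:=|\phi|^2e^{-2Bv}=|f|^2e^{-2\psi}$.
Then $\Delta\psi=BV\one_\Sigma v$, and
\[
 \Delta p=4|f'-2f\partial_\zeta\psi|^2e^{-2\psi}-2p\Delta\psi\ge-2BV\one_\Sigma\,vp .
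\]
Since $\phi$ and $A^*\phi$ are square integrable, $p$, $\nabla p$ and $\Delta p$ are integrable.
Hence
\[
 \int p=\int p\,(-\Delta+V\one_\Sigma)v=\int v\,(-\Delta+V\one_\Sigma)p\le V\int_\Sigma v(1+2Bv)\,p .
\]
The claim follows from $e^{-2B\mu}|\phi|^2\le p\le|\phi|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Landau}]
\emph{Step 1: Upper bound on $\Cspec$.}
Fix $V>0$ and $\theta\in(0,1)$.
For $r\le1$ and $\eta>0$, let $\Sigma'$ be the union of those squares of the grid $r\ZZ^2$ in which $\Sigma$ has density at least $\eta$.
The set $Z:=\Sigma\setminus\Sigma'$ has measure at most $9\eta$ in every unit square.
For small $\eta$, the set $\Sigma\setminus Z\subset\Sigma'$ is therefore thick, with parameters independent of $r$ and $\eta$.
The integrands in~\eqref{eq:FK} for $\Sigma$ and $\Sigma\setminus Z$ differ by at most
\[
 V\int_0^t\mathbb P_x(b_s\in Z)\drm s\le V\int_0^t\min\{1,C\eta(1+1/s)\}\drm s .
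\]
By dominated convergence, we can fix $\eta$ such that
\[
 \|v_V^{\Sigma'}\|_\infty\le\|v_V^\Sigma\|_\infty+\theta\qquad\text{for every }r\le1 .
\]
Take $R$ from Lemma~\ref{lem:Remez} for this $\eta$ and $\theta$ in dimension two, and let $r:=1/R$.

Let $\phi\in\ran\one_{(-\infty,NB]}(H_B)$.
For $x\in\Sigma'$, apply Lemma~\ref{lem:Remez} to $\xi\mapsto\Phi_{(x,0)}(r\xi,0)$ and the set $\{\xi\in[-1,1]^2:x+r\xi\in\Sigma\}$.
Let $W$ be a fixed left-invariant differential operator.
Then $W\phi(x)$ is a linear combination of derivatives of this function at $0$, with coefficients polynomial in $B$ and independent of $x$.
Cauchy's estimates, H\"older's inequality and Lemma~\ref{lem:analytic} for the radius $rR=1$ give, for large $B$,
\[
 \|W\phi\|_{L^2(\Sigma')}\le CB^Ce^{C_0\theta B}\|\phi\|_{L^2(\Sigma)}^{1-\theta}\|\phi\|^\theta .
\]
Here $C_0$ is an absolute constant, and $C$ is independent of $B$ and $\phi$.
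For a level $m=2n+1\le N$, choose
\[
 W=A^n\prod_{0<m'\le N,\ m'\ne m}(L-m'D).
\]
Then $W\phi$ lies in the lowest level.
By~\eqref{eq:lower}, for $B\ge1$ its norm dominates that of the component of $\phi$ in the level $m$.
Applying Lemma~\ref{lem:LLL} with $\Sigma'$ and summing over $m$, we obtain
\[
 \limsup_{B\to\infty}\frac{\log\Cspec(B,NB)}{B}\le\frac{\|v_V^\Sigma\|_\infty+(1+C_0)\theta}{1-\theta}.
\]
Now let $\theta\to0$ and $V\to\infty$.

\emph{Step 2: Lower bound on $\Cspec$.}
For $j\in\NN$ choose $x_j$ with $v_j^\Sigma(x_j)\ge\cT(\Sigma)-1/j$.
Put $v_j:=v_j^\Sigma(x_j+\cdot)$ and $\Sigma_j:=\Sigma-x_j$.
The functions $v_j$ are uniformly bounded, and $v_j+|\zeta|^2/4$ is subharmonic.
Along a subsequence, $\one_{\Sigma_j}\to\rho$ in the weak-$*$ sense, and $v_j\to v$ in $L^1_{\mathrm{loc}}$.
Here $v\ge0$ is bounded and $v+|\zeta|^2/4$ is subharmonic.
The sub-mean value inequality gives $v(0)\ge\cT(\Sigma)$.
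Testing $j\one_{\Sigma_j}v_j=1+\Delta v_j$ against functions in $C_0^\infty$ shows that $\rho v=0$ almost everywhere.

We use the Ohsawa--Takegoshi theorem in the following form~\cite{OT,Ohsawa}.
For every subharmonic $\psi$ on $\CC$ with $\psi(0)>-\infty$, there is an entire $f$ with $f(0)=1$ and
\[
 \int|f|^2e^{-\psi}(1+|\zeta|^2)^{-2}\le Ce^{-\psi(0)},
\]
where $C$ is absolute.
Take $\theta\in(0,1)$, $B\ge4/\theta$ and $\psi=2B(1-\theta)(v+|\zeta|^2/4)$.
Then $\phi:=fe^{-B|\zeta|^2/4}$ satisfies
\[
 \int\rho|\phi|^2\le\int|\phi|^2e^{-2B(1-\theta)v}\le Ce^{-2B(1-\theta)\cT(\Sigma)} .
\]
Since $v$ is bounded, $\phi$ lies in the lowest level, and $\|\phi\|^2\ge2\pi/B$ because $f(0)=1$.
The magnetic translates of $\phi$ by $x_j$ also lie in this level.
Their squared norms on $\Sigma$ converge to $\int\rho|\phi|^2$.
Hence $\liminf B^{-1}\log\Cspec(B,B)\ge(1-\theta)\cT(\Sigma)$, and the first limit is proved.

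\emph{Step 3: The control cost.}
Testing with the lowest level gives $\sqrt T\,\Cobs(B,T)\ge e^{-BT}\Cspec(B,B)$.
For the converse, we use the control cost bound of~\cite[Section~6.1]{PT}.
For each $s>0$ there is $C_s$, depending on $s$ and $\Sigma$, with
\begin{equation}\label{eq:apriori}
 \Cobs(B,s)\le C_se^{C_sB}\qquad\text{for all }B\ge0 .
\end{equation}
Let $3s<T$, $N\ge\max\{1,C_s/s\}$ and $u(t)=e^{-tH_B}u_0$.
Write $\cO:=\|u\|_{L^2((0,T)\times\Sigma)}$.
For $t\ge2s$, the part of $u(t)$ with energy above $NB$ has norm at most $e^{-NBs}\|u(s)\|\le C_s\cO$.
Thus
\[
 \|u(t)\|\le\Cspec(B,NB)\big(\|u(t)\|_{L^2(\Sigma)}+2C_s\cO\big).
\]
Average over $t\in(2s,3s)$ and use $\|u(T)\|\le e^{-B(T-3s)}\|u(3s)\|$.
This gives
\[
 \Cobs(B,T)\le Ce^{-B(T-3s)}\Cspec(B,NB).
\]
As $s$ is arbitrarily small, the second limit follows.

By Plancherel's theorem in $z$, \eqref{eq:obs} holds for $\Sigma\times\RR$ if and only if $\Cobs(\cdot,T)$ is essentially bounded on $\RR$.
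This function is even by complex conjugation and locally bounded by~\eqref{eq:apriori}.
As $B\to\infty$, it tends to zero if $T>\cT(\Sigma)$ and to infinity if $T<\cT(\Sigma)$.
\end{proof}

\subsection{Plates and helices}

Our last two results concern sets which are not invariant in $z$.

\begin{corollary}\label{cor:plate}
Let $r,a>0$.
If $S$ is disjoint from a left translate of the plate $\{|\zeta|<r,\ |z|<a\}$, then $\Tmin(S)\ge r^2/(4d)$.
Equality holds if $S$ is the complement of the plate.
In particular, $\Tmin(S)>0$ unless $S$ is dense.
\end{corollary}

\begin{proof}
By left invariance, assume that $S$ misses the plate itself.
On $(0,\infty)\times S$, the function $w$ takes its values in
\[
 K:=\{\im w\ge0\}\cap\big(\{|\re w|\ge a\}\cup\{\im w\ge r^2/4\}\big).
\]
The set $K\cup\{\infty\}$ is compact in the Riemann sphere and has connected complement.
If $T<r^2/(4d)$, it does not contain $w(T,e)=idT$.
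Runge's theorem gives a rational function $p$, with its only pole at $-i$, such that $|p(idT)|>\sup_K|p|$.
Then $F=p(w)$ violates $(\mathrm H_T)$.

Conversely, let $r'>r$ and $T>r'^2/(4d)$.
The complement of the plate contains a neighbourhood $(S')^\epsilon$ of $S':=\{|\zeta|\ge r'\}$.
A point of $\{T\}\times\HH$ with $|\zeta|<r'$ lies in a complex ball $\{|\zeta|\le r',\ w=\mathrm{const}\}$ inside $\{t>0\}$.
The boundary of this ball lies in $(0,T)\times S'$.
By the maximum principle, $S'$ satisfies $(\mathrm H_T)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{corollary}\label{cor:helix}
Let $d=1$, $\ell>0$ and
\[
 S_\pm:=\bigcup_{\gamma\in\ell\ZZ^2\times\{0\}}\gamma\cdot\{(e^{\pm iz},z):z\in\RR\}.
\]
Then $\Tmin(S_+^\epsilon)<\infty$ for all $\ell,\epsilon>0$, while $\Tmin(S_-^\epsilon)=\infty$ if $\ell$ is large and $\epsilon$ is small.
\end{corollary}

\begin{proof}
Consider the bounded holomorphic function
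\[
 \Theta(t,g):=\sum_\gamma(\zeta e^{iw})(t,\gamma^{-1}g).
\]
It satisfies $\Theta(t,g)=e^{-t}\Theta(0,g)$ and changes sign under $z\mapsto z+\pi$.
At $t=0$, the term indexed by $\gamma$ equals $e^{-1/4}$ on the corresponding helix of $S_-$.
The sum of the other terms is uniformly small near this helix if $\ell$ is large.
Hence $\re\Theta>0$ on $(0,\infty)\times S_-^\epsilon$ for small $\epsilon$.
So $F=e^{-\Theta}$ violates $(\mathrm H_T)$ for every $T$.

For $S_+$, consider the holomorphic half-planes
\[
 s\mapsto(\zeta,w)=(e^{is}+c,\ s+i),\qquad\im s\ge0,\quad|c|<c_0 .
\]
If $c_0$ is small, they lie in $\{t>0\}$ and have their boundaries in $(0,2)\times S_+^{\epsilon/2}$.
They cover $\{|\zeta|<c_0/2,\ t\ge R\}$ for some $R\geq2$.
The same applies to their left translates by $\gamma$.
Let $\Sigma$ be the union of the discs of radius $c_0/2$ centred at $\ell\ZZ^2$.
By the Phragm\'en--Lindel\"of principle, every bounded holomorphic $F$ satisfies
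\[
 \sup_{[R,\infty)\times\Sigma\times\RR}|F|\le\sup_{(0,2)\times S_+^{\epsilon/2}}|F| .
\]
Since $\Sigma$ is thick, Theorems~\ref{thm:main} and~\ref{thm:Landau} give
\[
 \Tmin(S_+^\epsilon)\le\tau(S_+^{\epsilon/2})\le R+\tau(\Sigma\times\RR)\le R+\cT(\Sigma)<\infty .\qedhere
\]
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:Remez}}\label{app}

The multivariate Remez inequality~\cite{BG} states the following.
For a polynomial $P$ of degree at most $l$ and a measurable set $E'\subset[-1,1]^n$,
\[
 \sup_{[-1,1]^n}|P|\le\Big(\frac{4n2^n}{|E'|}\Big)^l\sup_{E'}|P| .
\]
Bernstein's inequality on ellipses, applied in each variable, gives $\sup_{\mathbb D_2}|P|\le5^{nl}\sup_{[-1,1]^n}|P|$.
We may assume $\eta\le2^n$.
Put
\[
 b:=\frac{8n10^n}{\eta},\qquad R:=2b^{1/\theta},\qquad M:=\sup_{\mathbb D_R}|\Phi|,\qquad a:=\Big(\frac2\eta\Big)^{1/2}\|\Phi\|_{L^2(E)} .
\]
If $a=0$, then $\Phi=0$, and if $a\ge M$, there is nothing to prove.
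So let $0<a<M$.
By Chebyshev's inequality, the set $E':=\{x\in E:|\Phi(x)|\le a\}$ has measure at least $\eta/2$.

Let $l\ge0$ be minimal with $M(2/R)^{l+1}\le a$.
Then $b^l=(R/2)^{\theta l}\le(M/a)^\theta$.
Let $P$ be the Taylor polynomial of $\Phi$ at $0$ of degree $l$.
Cauchy's estimate on complex lines gives $|\Phi-P|\le2M(2/R)^{l+1}\le2a$ on $\mathbb D_2$.
Hence $|P|\le3a$ on $E'$, and
\[
 \sup_{\mathbb D_2}|\Phi|\le3ab^l+2a\le5a^{1-\theta}M^\theta .
\]
This is the assertion. \qed

\end{document}
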